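\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\newcommand{\bit}[1]{\textbf{\textit{#1}}}

\begin{document}

\title[An algebraic Oka principle]{An algebraic Oka principle: \\ smooth proper rational varieties are $\A^1$-naive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth variety is called \textit{$\A^1$-naive} if its motivic mapping spaces out of smooth affine schemes are computed by actual morphisms and polynomial homotopies. The main known sources of examples are homogeneous spaces and varieties without affine lines. We prove that, over an infinite field, a smooth variety is $\A^1$-naive as soon as it receives a morphism from an affine space that has a rational section. This covers every smooth proper rational variety. The proof shows that restriction along closed immersions of smooth affine schemes is a \textit{Kan fibration} of simplicial spaces, and so it also yields an extension theorem for morphisms. As an application, the Koras--Russell cubic is a retract of $\A^4$. Hence Costa's question on retracts of polynomial rings has a negative answer in characteristic zero in four variables, the least possible number.
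\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Naive and genuine $\A^1$-homotopies}

Let $X$ be a smooth variety over a field $k$, and let $U$ be a smooth affine $k$-scheme. There are two natural spaces of maps from $U$ to $X$. The \textit{naive} one is the geometric realization of the simplicial set $\Sing X(U)$ of morphisms from $U \times \A^n$ to $X$, with $\A^n$ viewed as an algebraic simplex. The \textit{genuine} one is the mapping space in the $\A^1$-homotopy theory of Morel--Voevodsky \cite{MV}. The first consists of polynomial formulas, while the second is accessible to obstruction theory. Following Asok--Hoyois--Wendt, one calls $X$ \bit{$\A^1$-naive} if they agree for all $U$.

This property is the basis of the applications of $\A^1$-homotopy theory to projective modules, where $X$ is a Grassmannian or a quadric. It fails for general smooth projective varieties \cite{BHS}, and the problem is to determine how far beyond homogeneous spaces it extends. To our knowledge it was open even for rational surfaces and for smooth projective toric varieties.

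The problem comes down to commuting a pullback with geometric realization: $X$ is $\A^1$-naive precisely when certain pullback squares, arising from Nisnevich covers, remain pullbacks after realization. The key idea of Mazel-Gee's paper \cite{MG} is that such a question about simplicial spaces can be settled by filling horns, with no need to choose the fillers uniquely or continuously. We follow this idea. The maps in a Nisnevich square are not themselves Kan fibrations, but the square is equivalent to one containing a restriction along a closed immersion, and there we can fill horns.

Call $X$ \bit{polynomially retract rational} if there is a morphism $\A^N \to X$ admitting a rational section. For such a smooth $X$ over an infinite field, our main result (Theorem \ref{main}) has two parts.
\begin{enumerate}
\item For every closed immersion $Y \subset B$ of smooth affine schemes, the restriction map $\Sing X(B) \to \Sing X(Y)$ is a Kan fibration.
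\item The variety $X$ is $\A^1$-naive.
\end{enumerate}
Both statements also hold for quotient stacks of $X$ by products of general linear groups. For these, $\Sing$ is a simplicial space, and ``Kan fibration'' is meant in the sense of \cite{MG}. We highlight two consequences.
\begin{enumerate}
\item[(a)] Every smooth proper rational (or retract rational) variety over an infinite field is $\A^1$-naive.
\item[(b)] A morphism $Y \to X$ extends to a morphism $B \to X$ if and only if it extends in the $\A^1$-homotopy category.
\end{enumerate}
Statement (b) is an algebraic counterpart of the Oka principle with interpolation in complex analysis. The hypothesis is sharp: an $\A^1$-connected smooth variety satisfying (1) is polynomially retract rational (Corollary \ref{converse}).

\subsection{Relation to existing literature}

The closest earlier results are the following.
\begin{itemize}
\item Building on Morel \cite{Mor} and Schlichting \cite{Sch}, Asok--Hoyois--Wendt \cite{AHW1,AHW2,AHW3} proved $\A^1$-naivety for isotropic reductive groups, their Nisnevich classifying spaces, and many of their homogeneous spaces. Their input is homotopy invariance of torsors, and so it requires a group. We use their reduction of $\A^1$-naivety to excision. For a recent instance of the question in a specific case, see \cite[Remark 3.4]{CMR}.
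\item Balwe--Sawant \cite{BS} showed that smooth proper retract rational varieties over an infinite field are naively $\A^1$-connected. This concerns the sheaf of path components, whereas (a) concerns entire mapping spaces.
\item For sheaves on smooth manifolds, an analogous descent theorem was proved by Berwick-Evans--Boavida de Brito--Pavlov \cite{BBP}, using Kan conditions on simplicial spaces.
\end{itemize}
Our proofs also borrow several techniques.
\begin{itemize}
\item Rescaling the time variable, and patching with partitions of unity, are due to Quillen \cite{Qui}.
\item Perturbing maps by sprays is due to Gromov \cite{Gro}. Sprays on complete uniformly rational varieties were constructed in \cite{AKZ}.
\item Descending along an \'etale neighborhood to an open subset of affine space is the method of Lindel \cite{Lin}.
\item Our passage from generic to local rational parametrizations is modeled on Banecki's theorem \cite{Ban} that smooth retract rational varieties are uniformly retract rational.
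\end{itemize}
The main new steps are the parametrization of families of \textit{paths} (Lemma \ref{key}) and the deduction of excision from horn filling (Proposition \ref{excision}).

\subsection{Retracts of affine space}

In 1977, Costa \cite{Cos} asked whether every retract of the $k$-algebra $k[x_1,\dots,x_n]$ is a polynomial algebra, and proved this for $n \leq 2$. Nagamine \cite{Nag} proved it for $n=3$ in characteristic zero. In positive characteristic it fails for $n=4$, by Gupta's counterexample to cancellation \cite{Gup}.

The Koras--Russell cubic $x+x^2y+z^2+t^3=0$ is not isomorphic to $\A^3$ \cite{ML}, but it is $\A^1$-contractible \cite{DF}. Statement (b) turns this homotopical fact into an actual retraction of $\A^4$ onto the cubic. So the answer to Costa's question is negative for $n=4$ in characteristic zero (Corollary \ref{costa}). We do not decide whether the cylinder over the cubic is an affine space.

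\subsection{Conventions}

All schemes and rings are over a field $k$. A \textit{variety} is an integral separated scheme of finite type. We write $[U,X]$ for the set of maps in the unpointed $\A^1$-homotopy category. Spaces and their limits are understood $\infty$-categorically.

We fix a closed embedding of each affine variety $X$ in an affine space. Thus points of $X(T)$ are vectors with entries in the ring $T$, and congruences between them are meant entrywise.

\subsection{Outline}

\begin{itemize}
\item In \S\ref{s defs}, we give the definitions and recall two criteria from the literature.
\item In \S\ref{s exs}, we give examples.
\item In \S\ref{s main}, we state the main theorem, reduce it to three propositions, and derive its corollaries.
\item In \S\ref{s aux}, we collect results on \'etale neighborhoods and state the key lemma.
\item In \S\ref{s fib}, we deduce excision from the Kan condition.
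\item In \S\ref{s proof}, we verify the Kan condition.
\item In \S\ref{s key}, we prove the key lemma.
\end{itemize}

\section{Charts and singular complexes: definitions}\label{s defs}

\begin{defn}
A \bit{chart} of a variety $X$ is a nonempty open subscheme $X^\circ$ together with a factorization
\[ X^\circ \xrightarrow{\iota} \A^N \xrightarrow{r} X \]
of its inclusion. We call $X$ \bit{polynomially retract rational} if it has a chart, and \bit{uniformly} so if it is covered by charts.
\end{defn}

The map $r$ must be defined on all of $\A^N$. Allowing an open subscheme of $\A^N$ instead gives Saltman's \textit{retract rationality} \cite{Sal}.

\begin{defn}
For a ring $A$, put $A[\Delta^n] = A[t_0,\dots,t_n]/(\sum t_i - 1)$. For a presheaf of spaces $\F$ on $k$-schemes, write $\F(A) = \F(\Spec A)$, and let $\Sing\F(A)$ be the simplicial space $\F(A[\Delta^\bullet])$. We call $\F$ \bit{$\A^1$-naive} if for every smooth $A$, the natural map from $|\Sing\F(A)|$ to the motivic mapping space from $\Spec A$ to $\F$ is an equivalence.
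\end{defn}

The functor $|\Sing\F(-)|$ inverts the maps $A \to A[w_1,\dots,w_m]$ for every $\F$ \cite[\S 2.3]{MV}.

\begin{defn}
An \bit{\'etale neighborhood} $(R \to R',f)$ is an \'etale ring map together with an element $f \in R$ such that $R/f \cong R'/f$.
\end{defn}

If $f$ is not a zero divisor, flatness then gives
\begin{equation}\label{nbhd}
R/f^n \cong R'/f^n \quad \text{for all } n, \qquad R_f/R \cong R'_f/R'.
\end{equation}

\begin{thm}[{\cite[Proposition 2.1.3]{AHW2}, based on \cite{AHW1}}]\label{ahw}
A presheaf $\F$ is $\A^1$-naive provided that $\F(\emptyset)$ is contractible and that
\[ |\Sing\F(R)| \to |\Sing\F(R')| \times_{|\Sing\F(R'_f)|} |\Sing\F(R_f)| \]
is an equivalence for every \'etale neighborhood with $R$ smooth.
\end{thm}

\begin{defn}
A map $E \to E'$ of simplicial spaces is a \bit{Kan fibration} if for every horn $\Lambda^n_i \subset \Delta^n$, the map
\[ E_n \to \Map(\Lambda^n_i,E) \times_{\Map(\Lambda^n_i,E')} E'_n \]
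is surjective on path components.
\end{defn}

\begin{thm}[{\cite[Corollary 6.7]{MG}; see also \cite[\S A.5]{SAG}}]\label{mg}
Geometric realization preserves pullbacks of simplicial spaces along Kan fibrations.
\end{thm}

For simplicial sets this is classical. The version for simplicial spaces is what allows us to treat stacks.

\begin{defn}
Let $\F$ be a presheaf of spaces on $k$-schemes.
\begin{itemize}
\item We call $\F$ a \bit{patching presheaf} if, as a functor of rings, it preserves filtered colimits, the terminal object, and all fiber products $A \times_C B$ with $B \to C$ surjective.
\item We say that $\F$ has the \bit{homotopy extension property} if $\Sing\F(A) \to \Sing\F(A/I)$ is a Kan fibration whenever $A$ and $A/I$ are smooth.
\end{itemize}
\end{defn}

\section{Charts and singular complexes: examples}\label{s exs}

\begin{ex}\label{stack}
Let $G$ be a finite product of general linear groups acting on a variety $X$. Then the quotient stack $[X/G]$ is a patching presheaf. Indeed, its points are pairs of a $G$-torsor $P$ and an equivariant map $P \to X$. It preserves filtered colimits by finite presentation. Torsors patch because projective modules do \cite[\S 2]{Mil}. Maps out of $P$ patch because $P$ is affine and flat over the base, and $\Spec$ takes the fiber products in question to pushouts of schemes \cite[Th\'eor\`eme 5.1]{Fer}.
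\end{ex}

\begin{ex}
A variety receiving a birational morphism from an affine space has a chart. A variety covered by open copies of affine space, such as a smooth complete split toric variety, is covered by charts.
\end{ex}

\begin{ex}\label{KR}
Let $k$ have characteristic zero, and let $m,a,b \geq 2$ with $a,b$ coprime. The \textit{Koras--Russell threefold of the first kind}
\[ X_{m,a,b} = \{ x^m y = x + z^a + t^b \} \subset \A^4 \]
is smooth, and we claim that it has a chart. The curve $z^a+t^b=0$ has a smooth rational point, namely $(1,-1)$ or $(-1,1)$. By Hensel's lemma there are $\zeta,\tau \in k[x]$ with $x + \zeta^a + \tau^b \equiv 0 \bmod x^m$. The formulas
\[ z = \zeta(x) + x^m u, \qquad t = \tau(x) + x^m v, \qquad y = (x+z^a+t^b)/x^m \]
are then polynomial in $x,u,v$. They define a morphism $\A^3 \to X_{m,a,b}$ which is an isomorphism over $x \neq 0$.
\end{ex}

\begin{lem}\label{torsor}
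Let $E \to X$ be a torsor under a vector bundle on a variety. The preimage of a chart of $X$ is a chart of $E$. Conversely, if $E$ is covered by charts then so is $X$.
\end{lem}

\begin{proof}
Given a chart $(X^\circ,\iota,r)$, the inclusion of $E|_{X^\circ}$ factors through $r^*E$. This is a vector bundle over $\A^N$, hence a retract of a trivial one, which is an affine space. For the converse, compose a local section of $E \to X$, a chart of $E$, and the projection.
\end{proof}

Recall that every smooth variety admits such a torsor whose total space is affine, its \textit{Jouanolou--Thomason device} \cite[Proposition 4.4]{Wei}.

\begin{lem}\label{big}
If $k$ is infinite, then every open subscheme $D \subset \A^d$ whose complement $Z$ has codimension at least $2$ is covered by charts.
\end{lem}

\begin{proof}
We may assume $Z \neq \emptyset$. Let $\overline{Z} \subset \PP^d$ be its closure, and let $z \in D(\overline{k})$. The lines joining $z$ to points of $\overline{Z}$ sweep out a closed set of dimension at most $d-1$. Choose a rational point of $\A^d$ outside this set, and make it the origin. Then $0 \in D$, and projection from $0$ takes $\overline{Z}$ to a closed subset of $\PP^{d-1}$ missing the image of $z$.

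So there is a homogeneous polynomial $q$ over $k$ that vanishes on $Z$ but not at $z$. The morphism
\[ r : \A^d \times \A^1 \to \A^d, \qquad r(u,\lambda) = \lambda q(u) u \]
lands in $\{0\} \cup \{q \neq 0\} \subset D$. Over $\{q \neq 0\}$ it has the section $u \mapsto (u,1/q(u))$.
\end{proof}

\begin{ex}\label{proper}
If $k$ is infinite, every proper retract rational variety $X$ has a chart. Indeed, factor the inclusion of a dense open subscheme as $X^\circ \to U \to X$ with $U \subset \A^d$ open. By the valuative criterion, $U \to X$ extends over an open $D$ as in Lemma \ref{big}. Now use a chart of $D$ containing the image of the generic point of $X^\circ$.
\end{ex}

\section{The statement of the algebraic Oka principle}\label{s main}

\begin{thm}\label{main}
Let $X$ be a smooth polynomially retract rational variety. If $k$ is finite, assume that it is uniformly so. Let $G$ be a finite (possibly empty) product of general linear groups acting on $X$. Then $[X/G]$ has the homotopy extension property and is $\A^1$-naive.
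\end{thm}

\begin{proof}
We combine three results proved below.
\begin{itemize}
\item If $k$ is infinite, $X$ is covered by charts by Proposition \ref{uniform}.
\item Hence $[X/G]$ has the homotopy extension property, by Proposition \ref{hep}.
\item It is a patching presheaf (Example \ref{stack}), so it is $\A^1$-naive by Proposition \ref{excision}. \qedhere
\end{itemize}
\end{proof}

In view of Example \ref{proper}, we obtain the result in the title.

\begin{cor}
Every smooth proper retract rational variety over an infinite field is $\A^1$-naive. \qed
\end{cor}

\begin{cor}\label{oka}
Let $X$ be as in Theorem \ref{main}, and let $Y \subset B$ be a closed immersion of smooth affine schemes.
\begin{enumerate}
\item Every class in $[B,X]$ is represented by a morphism. Any two representatives are the two ends of a single morphism $B \times \A^1 \to X$.
\item A morphism $Y \to X$ extends to $B$ if and only if its class lies in the image of $[B,X] \to [Y,X]$.
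\end{enumerate}
\end{cor}

\begin{proof}
We have $[B,X] = \pi_0 \Sing X(B)$, and likewise for $Y$. The homotopy extension property for $\emptyset \subset B$ says that $\Sing X(B)$ is a Kan complex, which gives (1). The image of a Kan fibration is a union of components, which gives (2).
\end{proof}

\begin{cor}\label{retract}
A smooth affine variety $X$ over an infinite field is a retract of an affine space if and only if it is $\A^1$-contractible and polynomially retract rational. In that case, every closed embedding of $X$ in a smooth affine scheme has a retraction.
\end{cor}

\begin{proof}
Both properties clearly hold for retracts of affine spaces. Conversely, a chart provides a rational point, and the set $[X,X]$ has one element. So the identity has the same class as a constant map, and Corollary \ref{oka}(2) applies with $Y=X$.
\end{proof}

\begin{cor}\label{costa}
In characteristic zero, each $X_{m,a,b}$ is a retract of $\A^4$. In particular, $\mathbb{C}[x,y,z,t]$ has a retract that is not a polynomial algebra.
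\end{cor}

\begin{proof}
The main theorem of \cite{DF} states that $X_{m,a,b}$ is $\A^1$-contractible over every field of characteristic zero. By Example \ref{KR}, Corollary \ref{retract} applies. Finally, $X_{2,2,3}$ is the Koras--Russell cubic, which is not isomorphic to $\A^3_{\mathbb{C}}$ \cite{ML}.
\end{proof}

\begin{cor}\label{converse}
A smooth variety $X$ over an infinite field is polynomially retract rational if and only if it is $\A^1$-connected and has the homotopy extension property.
\end{cor}

\begin{proof}
Suppose that $X$ has a chart. It has the homotopy extension property by Theorem \ref{main}, and it is covered by charts by Proposition \ref{uniform}. A point of $X$ over a local ring lies in a chart $(X^\circ,\iota,r)$, and so is homotopic to $r(0)$. Any two charts share a rational point, because $r$ is dominant. Since $X \to \pi_0^{\A^1}(X)$ is an epimorphism of sheaves \cite[\S 2, Corollary 3.22]{MV}, $X$ is $\A^1$-connected.

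Conversely, the homotopy extension property implies that $X$ is $\A^1$-naive (Proposition \ref{excision}). Evaluate the trivial sheaf $\pi_0^{\A^1}(X)$ on $k$ and on $k(X)$. We find that $X$ has a rational point, and that the inclusion of some nonempty affine open $X^\circ$ lies in the component of a constant map in $\Sing X(X^\circ)$. It therefore extends along a closed embedding $X^\circ \subset \A^N$.
\end{proof}

\begin{rem}
The homotopy extension property cannot be strengthened to allow singular $Y$. Let $Y \subset \A^2$ be the cuspidal cubic. Then $Y \times \A^1$ carries nontrivial line bundles that are trivial on $Y \times \{0\}$, and these do not extend to $\A^3$. So the strengthened property already fails for $B\mathbb{G}_m$.
\end{rem}

\section{Auxiliary results on \'etale neighborhoods}\label{s aux}

We use Gabber's presentation lemma in the following weak form. See \cite[Theorem 3.1.1]{CTHK} for infinite fields and \cite{HK} for finite fields.

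\begin{thm}\label{gabber}
Let $Y$ be a smooth affine variety of dimension $d$, let $\varphi \neq 0$ be a function on $Y$, and let $z$ be a closed point at which $\varphi$ vanishes. Then there are an affine open $\Spec R' \subset Y$ containing $z$ and an \'etale neighborhood $(R \to R',f)$ such that $R = k[x_1,\dots,x_d]_g$ for some $g$, and $R'_f = R'_\varphi$.
\end{thm}

The next lemma removes the poles of a parametrization, at the cost of adding the coordinates of $\Spec R$ as further parameters.

\begin{lem}\label{descend}
Let $(R \to R',f)$ be an \'etale neighborhood of noetherian domains, with $f \neq 0$. Let $M$ be an affine $k$-scheme of finite type, let $U = \{q \neq 0\} \subset \A^N$, and let $r : U \to M$ be a morphism. Suppose that $h \in M(R')$ and $j \in U(R'_f)$ satisfy $r(j)=h$. Then $h$ factors as
\[ \Spec R' \xrightarrow{v} \Omega \xrightarrow{\rho} M, \]
where $\Omega \subset \A^N_R$ is open, $v$ is an $R$-morphism, and $\rho(w) = r(j_0 + f^n w)$ as a rational map, for some $j_0 \in (R_f)^N$ and some $n$. If $q=1$, we may take $\Omega = \A^N_R$.
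\end{lem}

\begin{proof}
Embed $M$ in an affine space, and write $r = P/q^a$ with $P$ a vector of polynomials. Consider
\[ Q(w') = \frac{q(j+f^n w')}{q(j)} \qquad \text{and} \qquad P'(w') = \frac{P(j+f^n w')}{q(j)^a} \]
as polynomials in $w' = (w'_1,\dots,w'_N)$. Their constant terms are $1$ and $h$. Each coefficient of degree $e \geq 1$ is $f^{ne}$ times an element of $R'_f$ that does not depend on $n$. Fix $n$ so large that all the coefficients lie in $R'$.

By \eqref{nbhd} we can write $j = j_0 + f^n v$ with $j_0 \in (R_f)^N$ and $v \in (R')^N$. Let $\Omega \subset \A^N_R$ be the locus where the vector of rational functions $\rho(w) = r(j_0+f^n w)$ is regular. Over $R'$ we have
\[ \rho(w) = P'(w-v)/Q(w-v)^a . \]
This is regular where $Q(w-v) \neq 0$, and it takes the value $h$ on the section $w=v$. A rational function that becomes regular after a flat local extension of local domains is already regular. So $\Omega$ contains the image of $\{Q(w-v) \neq 0\}$, and in particular that of $v$.

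If $q=1$, then $\Omega$ contains both $\A^N_{R_f}$ and the image of $\A^N_{R'}$, and these cover $\A^N_R$.
\end{proof}

\begin{prop}\label{uniform}
Over an infinite field, a smooth variety $X$ that has a chart is covered by charts.
\end{prop}

\begin{proof}
By Lemma \ref{torsor} we may assume that $X$ is affine. Take a chart $(X^\circ,\iota,r)$ with $X^\circ = \{\varphi \neq 0\}$, and let $z \notin X^\circ$ be a closed point. Choose $R$, $R'$, $f$ and $g$ by Theorem \ref{gabber}. After multiplying $f$ by a unit of $R$, we may assume that it is a polynomial with no factor in common with $g$.

Apply Lemma \ref{descend} with $q=1$ to the inclusion $h : \Spec R' \to X$ and to $j = \iota$. We obtain a morphism $\rho : \{g \neq 0\} \times \A^N \to X$. We also have the morphism $\{f \neq 0\} \times \A^N \to X$ given by $r$ on the second factor. Glue the two sources over $\{fg \neq 0\}$ by $w \mapsto j_0 + f^n w$. The result is a torsor $E$ under a vector bundle on $D = \A^d \setminus \{f=g=0\}$, with a morphism $E \to X$ through which $h$ factors.

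By Lemmas \ref{big} and \ref{torsor}, $E$ is covered by charts. A chart of $E$ containing the image of $z$ yields a chart of $X$ containing $z$.
\end{proof}

The following lemma is the main geometric input. It says that a family of paths with a smooth base is locally pulled back from a family with a rational base. We prove it in \S\ref{s key}.

\begin{lem}\label{key}
Let $X$ be an affine variety covered by charts, let $Y$ be a smooth affine scheme, and let $h : Y \times \A^1 \to X$ be a morphism. Then every closed point of $Y$ has an open neighborhood $Y^\circ$ over which $h$ factors as
\[ Y^\circ \times \A^1 \xrightarrow{v \times \mathrm{id}} \Omega \times \A^1 \to X, \]
with $\Omega$ an open subscheme of an affine space over $k$.
\end{lem}

\section{Fibrations and Nisnevich excision}\label{s fib}

\subsection{Horns as closed subschemes}

\begin{lem}\label{horns}
Let $\F$ be a patching presheaf, and let $I$ be an ideal of a ring $A$. Then $\Sing\F(A) \to \Sing\F(A/I)$ is a Kan fibration if and only if
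\[ \F(A[t_1,\dots,t_n]) \to \F\big(A[t_1,\dots,t_n]/(I \cdot t_1 \cdots t_n)\big) \]
is surjective on path components for all $n \geq 1$.
\end{lem}

\begin{proof}
For a subcomplex $K \subset \Delta^n$, let $A[K]$ be the quotient of $A[\Delta^n]$ by the monomials $\prod_{i \in J} t_i$, where $J$ runs over the nonempty sets of vertices that are not faces of $K$. Unions and intersections of subcomplexes correspond to intersections and sums of these ideals. This is clear in $A[t_0,\dots,t_n]$, and it passes to $A[\Delta^n]$, which is the degree zero part of the localization at $\sum t_i$. Hence
\[ A[K \cup K'] = A[K] \times_{A[K \cap K']} A[K']. \]
Every subcomplex is empty, a simplex, or a union of two smaller subcomplexes. So induction gives $\F(A[K]) \simeq \Map(K,\Sing\F(A))$.

Now omit the variable $t_i$ and renumber the others. Then $A[\Delta^n] = A[t_1,\dots,t_n]$, and $A[\Lambda^n_i]$ is its quotient by $t_1 \cdots t_n$. The space of lifting problems for this horn is therefore the value of $\F$ on
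\[ A[\Lambda^n_i] \times_{(A/I)[\Lambda^n_i]} (A/I)[\Delta^n] = A[t_1,\dots,t_n]/(I \cdot t_1 \cdots t_n). \qedhere \]
\end{proof}

\subsection{Excision}

\begin{prop}\label{excision}
A patching presheaf $\F$ with the homotopy extension property is $\A^1$-naive.
\end{prop}

\begin{proof}
We verify the hypothesis of Theorem \ref{ahw} for an \'etale neighborhood $(R \to R',f)$ with $R$ smooth. Since $\F$ and geometric realization preserve finite products, we may assume that $R$ is a domain. We may also assume that $f \neq 0$, since otherwise $R=R'$.

Choose generators $\bar y_1,\dots,\bar y_m$ of the $R$-algebra $R'$. They define a surjection $R_f[y] \to R'_f$ of smooth algebras. Put
\[ P = R' \times_{R'_f} R_f[y] = \{ p \in R_f[y] : p(\bar y) \in R' \}. \]
As $\F$ is a patching presheaf, $\Sing\F(P)$ is the corresponding pullback of simplicial spaces. The map $\Sing\F(R_f[y]) \to \Sing\F(R'_f)$ is a Kan fibration, so Theorem \ref{mg} gives
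\[ |\Sing\F(P)| \simeq |\Sing\F(R')| \times_{|\Sing\F(R'_f)|} |\Sing\F(R_f[y])|. \]
Here we may replace $R_f[y]$ by $R_f$. It remains to see that $|\Sing\F(-)|$ inverts $R \to P$. For this it is enough to show that $P$ is an increasing union of polynomial $R$-algebras.

By \eqref{nbhd}, there are $c_n \in R^m$ with $\bar y \equiv c_n \bmod f^n R'$, and then $c_{n+1} \equiv c_n \bmod f^n R$. So the polynomial algebras
\[ P_n = R\left[ \frac{y-c_n}{f^n} \right] \subset R_f[y] \]
increase with $n$ and are contained in $P$. Let $p \in P$, and choose $n$ with $f^n p \in R[y]$. Then $p(c_n + f^n w) - p(c_n)$ lies in $R[w]$. Substituting $w = (\bar y - c_n)/f^n$ shows that $p(c_n) \in R_f$ maps into $R'$. By \eqref{nbhd} it lies in $R$, and so $p \in P_n$.
\end{proof}

\section{The proof of the homotopy extension property}\label{s proof}

Until Proposition \ref{hep}, $X$ denotes an affine variety covered by charts. We will use the following observation of Quillen several times.

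\begin{rem}\label{dilate}
Let $T$ be a domain, let $b \in T$ be nonzero, and let $H \in X(T_b[w])$ with $H(0) \in X(T)$, where $w$ is a tuple of variables. For large $n$, the point $H(b^n w)$ lies in $X(T[w])$ and is congruent to $H(0)$ modulo $b$. This is seen by clearing denominators in the nonconstant coefficients.
\end{rem}

We first show that the initial point of a path can be perturbed.

\begin{lem}\label{perturb}
Let $T$ be a noetherian domain and $J \subset T$ an ideal. Let $H \in X(T[t])$ and $x \in X(T)$ satisfy $x \equiv H(0) \bmod J$. Then there is $H' \in X(T[t])$ with $H'(0)=x$ and $H' \equiv H \bmod J$.
\end{lem}

\begin{proof}
If $J=T$ we take the constant path, so assume $J \neq T$. The argument has four steps.

\begin{enumerate}
\item Choose charts $(\{g_i \neq 0\},\iota_i,r_i)$ covering $X$, for $1 \leq i \leq l$. By Remark \ref{dilate}, for large $e$ the formula
\[ s_i(y,v) = r_i\big(\iota_i(y) + g_i(y)^e v\big) \]
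defines a morphism $s_i : X \times \A^{N_i} \to X$ with $s_i(y,0)=y$. Put $T' = (1+J)^{-1}T$ and $J' = JT'$, so that $1+J'$ consists of units. Put $\gamma_i = g_i(x)$.

\item We claim that for each $i$ and each ideal $\fa \subset T'$, there is an $n$ with the following property. If $y \in X(T')$ and $y \equiv x \bmod \fa + \gamma_i^n J'$, then $s_i(y,v) \equiv x \bmod \fa$ for some vector $v$ with entries in $J'$.

To see this, work in $\overline{T} = T'/\fa$ and drop the index $i$. Write $\iota = P/g^a$ with $P$ a vector of polynomials. We have $g(y) = \gamma u$ for some $u \in 1 + \gamma^{n-1}J'\overline{T}$, and $u$ is a unit. In $\overline{T}_\gamma$,
\[ \frac{\iota(x)-\iota(y)}{g(y)^e} = \frac{u^a P(x) - P(y)}{(\gamma u)^{a+e}}. \]
The numerator on the right has entries in $\gamma^{n-1}J'\overline{T}$. So this vector is the image of a vector $v$ with entries in $\gamma^{n'}J'$, where $n' = n-1-a-e$.

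By construction $s(y,v)=x$ over $\overline{T}_\gamma$. Also $s(y,v) \equiv y \equiv x \bmod \gamma^{n'}\overline{T}$. Thus the entries of $s(y,v)-x$ lie in $\gamma^{n'}\overline{T}$ and are killed by a power of $\gamma$. As $\overline{T}$ is noetherian, its $\gamma$-power torsion is killed by a single power $\gamma^c$. The entries therefore vanish as soon as $n' \geq c$, a condition independent of $y$.

\item Define ideals by descending induction: $\fa_l = 0$ and $\fa_{i-1} = \fa_i + \gamma_i^{n_i}J'$, where $n_i$ is provided by step (2) for $i$ and $\fa_i$. The $\gamma_i$ generate the unit ideal, so $\fa_0 = J'$.

Put $H_0 = H$. By step (2), we can successively choose vectors $v_i$ with entries in $J'$ such that the paths
\[ H_i(t) = s_i(H_{i-1}(t),v_i) \in X(T'[t]) \]
satisfy $H_i(0) \equiv x \bmod \fa_i$. Then $H_l(0)=x$ and $H_l \equiv H \bmod J'$.

\item The path $H_l$ is defined over $T_b$ for some $b \in 1+J$. By Remark \ref{dilate}, $H'(t) = H_l(b^n t)$ is defined over $T$ for large $n$. It is congruent to $H$ modulo $J$, because $T/J = T'/J'$ and $b \equiv 1$. \qedhere
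\end{enumerate}
\end{proof}

Next we fill one-dimensional horns.

\begin{lem}\label{paths}
Let $A$ be a smooth domain and $I$ an ideal with $A/I$ smooth. Let $x \in X(A)$ and $h \in X((A/I)[t])$ satisfy $x \equiv h(0) \bmod I$. Then $h$ lifts to $H \in X(A[t])$ with $H(0)=x$.
\end{lem}

\begin{proof}
Put $Y = \Spec A/I$, which we may assume is nonempty. A morphism from an open subscheme of $Y$ to an open subscheme of an affine space extends locally to $\Spec A$. So Lemma \ref{key} provides nonzero elements $b_1,\dots,b_l \in A$ generating the unit ideal of $A/I$, together with paths $h_i \in X(A_{b_i}[t])$ lifting $h$.

We will inductively construct integers $n_i \geq 1$ and points $H_i \in X(A[t_1,\dots,t_i])$ such that
\[ H_i(0)=x \qquad \text{and} \qquad H_i \equiv h(\phi_i) \bmod I, \qquad \text{where } \phi_i = \sum_{j \leq i} b_j^{n_j} t_j. \]
Start with $H_0=x$. Given $H_{i-1}$, put $T = A_{b_i}[t_1,\dots,t_{i-1}]$. Apply Lemma \ref{perturb} to the ideal $IT$, the path $h_i(\phi_{i-1}+t)$, and the point $H_{i-1}$. This gives $H' \in X(T[t])$ with
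\[ H'(0) = H_{i-1}, \qquad H'(t) \equiv h(\phi_{i-1}+t) \bmod IT. \]
By Remark \ref{dilate}, for large $n_i$ the point $H_i = H'(b_i^{n_i}t_i)$ is defined over $A$ and is congruent to $H_{i-1}$ modulo $b_i$.

We check the required congruence on each connected component of $Y$. Where $b_i$ is not identically zero, it holds by density. Where $b_i$ is identically zero, both sides equal $h(\phi_{i-1})$. This completes the induction.

Finally, choose $c_j \in A$ with $\sum c_j b_j^{n_j} \equiv 1 \bmod I$, and put $H(t) = H_l(c_1t,\dots,c_lt)$.
\end{proof}

\begin{lem}\label{all horns}
Let $A$ and $A/I$ be smooth, and let $n \geq 1$. Then every point $h$ of $X$ over $A[t_1,\dots,t_n]/(I \cdot t_1 \cdots t_n)$ lifts to $A[t_1,\dots,t_n]$.
\end{lem}

\begin{proof}
We may assume that $A$ is a domain. We use induction on $n$, for all $A$ and $I$ at once. The case $n=1$ is Lemma \ref{paths}.

For $n>1$, put $T = A[t_1,\dots,t_{n-1}]$ and $J = I \cdot t_1 \cdots t_{n-1}T$. The inductive hypothesis for $A[t_n]$ gives $H \in X(T[t_n])$ with $H \equiv h \bmod J$. Let $x \in X(T)$ be the restriction of $h$ to $t_n=0$. Lemma \ref{perturb} gives $H' \in X(T[t_n])$ that agrees with $h$ both modulo $J$ and modulo $t_n$. The intersection of these two ideals of $T[t_n]$ is generated by $I \cdot t_1 \cdots t_n$, so $H'$ lifts $h$.
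\end{proof}

\begin{prop}\label{hep}
Let $X$ be a smooth variety covered by charts, and let $G$ be a finite product of general linear groups acting on $X$. Then $[X/G]$ has the homotopy extension property.
\end{prop}

\begin{proof}
By Lemma \ref{horns}, we must extend to $\Spec A[t_1,\dots,t_n]$ a given morphism
\[ C = \Spec A[t_1,\dots,t_n]/(I \cdot t_1 \cdots t_n) \to [X/G], \]
where $A$ and $A/I$ are smooth. Write $G = \prod \mathrm{GL}_{d_i}$. Let $V_N$ be the product of the varieties of $d_i \times N$ matrices of rank $d_i$, and put $X_N = (X \times V_N)/G$. This is a bundle with fiber $X$ over a product of Grassmannians, trivial over the standard open affine spaces. So it is a smooth variety covered by charts.

Vector bundles on $C$ are generated by finitely many sections. Hence for large $N$ our morphism lifts, up to isomorphism, along $X_N \to [X/G]$. Since $C$ is affine, it lifts further to a Jouanolou--Thomason device of $X_N$. This is an affine variety covered by charts (Lemma \ref{torsor}), so Lemma \ref{all horns} provides the extension.
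\end{proof}

\section{The proof of Lemma \ref{key}}\label{s key}

We first treat the generic point of $Y$. The idea is to descend a path from a finite extension field after translating its Galois conjugates away to infinity.

\begin{lem}\label{generic}
Let $X$ be an affine variety covered by charts. Let $F \supset k$ be a field, let $p \in F[s]$ be monic, irreducible and separable, and put $S = F[s]_{(p)}$ and $K = S/p$. Then $X(S[t]) \to X(K[t])$ is surjective.
\end{lem}

\begin{proof}
Let $h \in X(K[t])$. It carries the generic point of $\A^1_K$ into some chart $(X^\circ,\iota,r)$. So $h = r(j)$ for a vector $j$ over $K[t][1/g]$, where $g \in K[t]$ is monic and, we may assume, nonconstant. We will construct an \'etale neighborhood to which Lemma \ref{descend} applies.

\begin{enumerate}
\item Let $\alpha \in K$ be the class of $s$. Write $p = (s-\alpha)p_1$ in $K[s]$, so that $p_1(\alpha) \neq 0$. Put
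\[ S_K = K \otimes_F S, \qquad S' = S_K[1/p_1] = K[s]_{(s-\alpha)}, \qquad c = \frac{1}{p_1(s)} - \frac{1}{p_1(\alpha)}. \]
Then $S' = S_K[c]$, $S'/p = K$, and $c \equiv 0 \bmod p$. The $S$-algebra map
\[ R = S[u] \to S'[t], \qquad u \mapsto t+c \]
is \'etale. Modulo $p$ it is the isomorphism $K[u] \cong K[t]$ with $u \mapsto t$.

\item We claim that $R \to S'[t]/g$ is surjective. The ring $S_K[t]/g$ is finite over $S$, and $S'[t]/g$ is generated over it by $c=u-t$. So $S'[t]/g$ is finite over $R$. By Nakayama's lemma, it suffices to check surjectivity over the two points of $\Spec S$.

Over the closed point this is clear. Over the generic point, extend scalars from $F(s)$ to $\overline{F}(s)$. The map becomes
\[ \overline{F}(s)[u] \to \prod_{\sigma : K \to \overline{F}} \overline{F}(s)[u] \big/ g^\sigma(u-c^\sigma), \]
where $\sigma$ runs over the $F$-embeddings. We must show that the polynomials $g^\sigma(u-c^\sigma)$ are pairwise coprime. The roots of each $g^\sigma$ lie in $\overline{F}$, so a common root for $\sigma \neq \sigma'$ would force $c^\sigma - c^{\sigma'} \in \overline{F}$. This is impossible, because $c^\sigma$ has a pole at $s = \sigma'(\alpha)$ and $c^{\sigma'}$ does not.

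\item So $Z' = \Spec S'[t]/g$ maps isomorphically onto a closed subscheme $Z \subset \Spec R$. A section of a separated \'etale map is open and closed, so $Z'$ is open and closed in the preimage of $Z$. By flat descent, $Z$ is therefore a Cartier divisor. As $R$ is factorial, $Z$ is cut out by a single element $f \neq 0$.

It follows that $f = gg'$ in $S'[t]$, with $g$ and $g'$ comaximal. The closed fibers of $Z$ and $Z'$ are the same subscheme of $\A^1_K$, so $g'$ is a unit modulo $p$. Put $R' = S'[t][1/g']$. Then $(R \to R',f)$ is an \'etale neighborhood, and $R/p = R'/p = K[t]$.

\item Through the inclusion $K[t] \subset R'$, regard $h$ as a point of $X(R')$ and $j$ as a vector over $R'_f$. Lemma \ref{descend} with $q=1$ gives a morphism $\rho : \A^N_R \to X$ and a vector $v \in (R')^N$ with $\rho(v)=h$. Choose $v_0 \in R^N$ with $v_0 \equiv v \bmod p$. Then $\rho(v_0) \in X(S[u])$ lifts $h$. \qedhere
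\end{enumerate}
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We may assume that $Y$ is connected, of dimension $d$. Its function field $K$ is separably generated over $k$. So $K = F[s]/p$, with $F = k(x_1,\dots,x_d)$ and $p$ as in Lemma \ref{generic}. The ring $S = F[s]_{(p)}$ is a local ring of $\A^{d+1}$.

By Lemma \ref{generic}, the path $h \in X(K[t])$ lifts to a path over $S$. Let $M$ be the scheme of morphisms $\A^1 \to X$ whose coordinates have degree at most $e$; it is affine and of finite type over $k$. For large $e$, we may view $h$ as a morphism $Y \to M$ and its lift as a point of $M(S)$.

This point spreads out to a morphism $r : U \to M$ on a principal open subscheme $U \subset \A^{d+1}$. The closed point of $\Spec S$ spreads out to a morphism $j : \{\varphi \neq 0\} \to U$, for some nonzero function $\varphi$ on $Y$. We have $r \circ j = h$, since this holds at the generic point.

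This proves the lemma at points where $\varphi \neq 0$. At a closed point where $\varphi$ vanishes, choose $(R \to R',f)$ by Theorem \ref{gabber}. Lemma \ref{descend} then factors $h : \Spec R' \to M$ through an open subscheme $\Omega \subset \A^{d+1}_R$. Since $\Spec R$ is open in $\A^d$, the scheme $\Omega$ is open in $\A^{2d+1}$. The morphism $\Omega \to M$ is the required family of paths.
\end{proof}

\end{document}
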